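\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ti}[1]{\tilde{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Connecting Calabi-Yau threefolds through non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Reid's fantasy in which conifold transitions are replaced by their analogs along curves of higher genus. Any finite collection of Calabi-Yau threefolds, blown up along disjoint smooth curves, occurs in the central fiber of a single semistable degeneration of non-K\"ahler threefolds with trivial canonical bundle. No hypothesis on rational curves is needed.
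\end{abstract}
\maketitle

\section{Introduction}

By a Calabi-Yau threefold we will mean a connected compact K\"ahler threefold with trivial canonical bundle and $b_1=0$. It is then projective. These manifolds fall into many topological types. Reid \cite{Re} proposed that they can nevertheless all be joined to one another, if non-K\"ahler threefolds with trivial canonical bundle and their degenerations are admitted as intermediate steps. This proposal, known as Reid's fantasy, is one of the principal motivations for the study of non-K\"ahler Calabi-Yau manifolds, see Tosatti \cite{To}.

The operation that Reid had in mind is the conifold transition \cite{Fr,Ti}. It replaces neighborhoods $S^2\times B^4$ of disjoint rational curves with normal bundle $\OO(-1)^{\oplus 2}$ by copies of $B^3\times S^3$. In semistable form, one blows up the curves, attaches a quadric threefold along each exceptional divisor, and smooths the resulting normal crossing space. Some explicit lists of threefolds, such as the complete intersections in products of projective spaces, are known to be connected by conifold transitions \cite{GH,Wa}. For arbitrary Calabi-Yau threefolds there are two difficulties. The required rational curves are not known to exist, and there is no general method for placing the smoothings of two different threefolds in one family.

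We will get around both difficulties by admitting curves of higher genus. The quadric is a compactification of $SL(2,\C)\cong\mathbb{H}^3\times S^3$. If $\Gamma\subset SL(2,\C)$ is a Schottky or quasi-Fuchsian group and $N$ is the associated compact $3$-manifold with boundary, then $\Gamma\backslash SL(2,\C)$ is compactified in the same way by the divisor $\de N\times\PP^1$. We call this compactification a \emph{cap}. Attaching a cap and smoothing replaces $\de N\times B^4$ by $N\times S^3$. The conifold transition is the case where $\Gamma$ is trivial and $N$ is a ball.

\begin{theorem}\label{main}
Let $X_1,\dots,X_r$ be any Calabi-Yau threefolds, and let $X_0$ be a smooth hypersurface of bidegree $(2,4)$ in $\PP^1\times\PP^3$. There is a proper holomorphic map $\mathcal{W}\to\Delta$ from a complex fourfold to a disc, with fibers $W_\tau$, such that:
\begin{enumerate}
\item $W_0$ is a reduced normal crossing divisor. It is the union of the blowups of $X_0,\dots,X_r$ along finitely many disjoint smooth curves, and of finitely many caps attached along the exceptional divisors.
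\item For $\tau\neq0$, $W_\tau$ is a connected complex manifold with trivial canonical bundle. There is a holomorphic family of volume forms on the $W_\tau$ which converges, on the complement of the curves in each $X_k$, to a holomorphic volume form of $X_k$.
\item For $\tau\ne0$, $W_\tau$ is not homotopy equivalent to a compact K\"ahler manifold. It is simply connected if all the $X_k$ are.
\end{enumerate}
\end{theorem}

In particular any two Calabi-Yau threefolds are limits of one and the same family of non-K\"ahler Calabi-Yau manifolds, so that they are connected by deformations and singular transitions. This cannot happen in a K\"ahler degeneration, where the geometric genus of the general fiber is at least the sum of those of the components of the central fiber. Theorem \ref{main} does not settle Reid's original formulation, which allows only nodes and asks for intermediate manifolds with $b_2=0$. Our curves have large genus, and $b_2(W_\tau)>0$.

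The curves that we use are complete intersections. They move in large families, and as a result the smoothing is heavily obstructed. The first obstruction has order $\tau^2$, and can be read as a system of forces on the curves and of torques on the quasi-Fuchsian caps. We show that a transverse zero of this system can be smoothed. We then find such a zero by packing many curves into small clusters, where the equations reduce to those for point vortices in the plane.

Several ingredients come from earlier work. The caps were studied by Guillot \cite{Gu}, and Fine and Panov \cite{FP} used the relation between the conifold and $\mathbb{H}^3$ to construct non-K\"ahler Calabi-Yau threefolds. The idea that $SL(2,\C)$ and its quotients are the geometries sourced by curves is due to Costello and Gaiotto \cite{CG}, in a noncompact physical setting. The deformation theory follows Friedman \cite{Fr2} and Kawamata-Namikawa \cite{KN}, whose results were applied to non-K\"ahler threefolds by Hashimoto-Sano \cite{HS}. Their unobstructedness theorems do not apply here, since the caps are not K\"ahler and the dualizing sheaf of $W_0$ is not trivial. Balancing conditions of a similar kind appear in Traizet's work on minimal surfaces \cite{Tr}, and stationary vortices were studied by O'Neil \cite{ON}.

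Section \ref{sectcap} describes the caps, and section \ref{sectsm} contains the smoothing criterion. In section \ref{secteq} we prove three nondegeneracy statements, from which Theorem \ref{main} is deduced in section \ref{sectpf}.

\section{Caps}\label{sectcap}

Let $G=SL(2,\C)$, and let $Q=\{\det A=y_0^2\}\subset\PP^4$ be its compactification by $\PP^1\times\PP^1$. The left and right actions of $G$ extend to $Q$, and $Q/SU(2)$ is the closed ball $\mathbb{H}^3\cup\PP^1$. Let $\Gamma\subset G$ be a lift of a Schottky or quasi-Fuchsian group of genus $g\geq2$, with domain of discontinuity $U$. Put
$$N=\Gamma\backslash(\mathbb{H}^3\cup U),\quad C=\Gamma\backslash U,\quad Y=\Gamma\backslash\big(G\cup(U\times\PP^1)\big),\quad Y^\circ=\Gamma\backslash G.$$
The compact threefold $Y$ is the \emph{cap}. In the quasi-Fuchsian case $C$ has two components, and we call $Y$ a \emph{bridge}. The curve $C$ inherits a projective structure $P_Y$, and $\OO(-1)$ descends to a square root $L$ of $K_C$, that is, a spin structure. The divisor $D=Y\setminus Y^\circ=C\times\PP^1$ has normal bundle $\NN^{-1}$, where $\NN=L\boxtimes\OO(-1)$.

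By the uniformization theorems of Koebe and Bers, a spin curve together with a handlebody over which the spin structure extends determines a cap. Two spin curves together with an orientation reversing diffeomorphism that matches the spin structures determine a bridge. The caps vary holomorphically with the curves.

Write $A=\left(\begin{smallmatrix}w_1&w_2\\u_1&u_2\end{smallmatrix}\right)$. Where $w_1\neq0$ we use the coordinates $(z,w_1,w_2)$ with $z=u_1/w_1$. In them the Haar form is $dz\wedge dw_1\wedge dw_2$. Where $w_2\neq 0$ we replace $z$ by
\begin{equation}\label{trans}
u_2/w_2=z+1/(w_1w_2).
\end{equation}
So $Y^\circ$ is asymptotic to the total space of $L\otimes\C^2$. The blowup of this total space along the zero section is $\NN$. On $\NN$, with $x=w_1$ and $\zeta=w_2/w_1$, the volume form is
$$x^2\omega,\qquad \omega=dz\wedge\frac{dx}{x}\wedge d\zeta .$$
On $Y$ the divisor $D$ is given by $y=1/w_1=0$, and the Haar form is $y^{-2}\omega$.

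Let $\G_k$ be the sheaf on $D$ of divergence-free vector fields on $\NN\setminus D$ that have weight $k$ under scaling of the fibers. The field $x^k(a\,x\de_x+b)$, with $b$ tangent to $D$, has divergence $x^k((k+2)a+\mathrm{div}\,b)$. Hence
\begin{equation}\label{graded}
\G_k\cong T_D\otimes\NN^{-k}=\big(L^{-k-2}\boxtimes\OO(k)\big)\oplus\big(L^{-k}\boxtimes\OO(k+2)\big),\quad k\neq-2.
\end{equation}
On a manifold with a volume form we write $\G$ for the sheaf of divergence-free fields. Let $\G_Y^{\leq k}$ be the sheaf of divergence-free sections of $T_Y(-\log D)(kD)$, so that $\G_Y^{\leq k}/\G_Y^{\leq k-1}=\G_k$. We denote by $S_m$ and $V_m$ the irreducible representations of dimension $m+1$ of the left and right copies of $G$. We regard $S_m$ as the polynomials of degree at most $m$, and so as a local subsystem of $L^{-m}$.

The next lemma goes back to Bers \cite{Be} when $m$ is even.

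\begin{lemma}\label{eichler}
For all $m\geq0$ the map $H^1(\Gamma,S_m)\to H^1(C,L^{-m})$ is an isomorphism.
\end{lemma}
\begin{proof}
The dimensions agree, so we prove injectivity. The operator $\de_z^{m+1}:L^{-m}\to L^{m+2}$ is surjective with kernel $S_m$. So a class in the kernel is represented on $C$ by the $S_m$-valued form $\phi(z)(\,\cdot-z)^m dz$, for some $\phi\in H^0(C,L^{m+2})$. If $m=0$, then Stokes' theorem on $N$ gives $\int_C\phi\, dz\wedge\overline{\phi\, dz}=0$, and the class vanishes.

If $m\geq1$, represent the class on $N$ by a form which near $C$ is the pullback of this one. At height $h$ in the upper half space its norm is $O(h^{1+m/2})$, so it is square integrable. On a complete hyperbolic $3$-manifold, every closed $L^2$ one-form with values in $S_m$, $m\geq1$, is exact \cite{MP}.
\end{proof}

\begin{lemma}\label{cohom}
(a) The map $H^1(Y,\OO)\to H^1(D,\OO)$ is injective.

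(b) The map $H^2(Y,\G_Y^{\leq-1})\to H^2(Y^\circ,\G)$ is injective. The classes in its image that vanish in $H^4(Y^\circ,\C)$ lie in a direct summand $H^2(\Gamma,\C)\otimes V_2$ of $H^2(Y^\circ,\G)$.
\end{lemma}
Here $\G$ is identified with the sheaf of closed holomorphic $2$-forms, so that $H^2(\G)$ is the degree $4$ hypercohomology of $\Omega^{\geq2}$.
\begin{proof}
We first claim that
\begin{equation}\label{mero}
H^*(Y,\OO(*D))=H^*(\Gamma,\C[G])=\bigoplus_m H^*(\Gamma,S_m)\otimes V_m.
\end{equation}
The left side is a union of finite-dimensional representations of $SU(2)$. It is computed by the Dolbeault complex of currents on $Y^\circ$ that extend to $Y$. The fibers of $Y^\circ\to N$ are totally real of maximal dimension. Hence pulling back, taking $(0,q)$-parts and pairing with matrix coefficients identifies the $V_m$-isotypic part of this complex with the de Rham complex of extendible $S_m$-valued currents on $N$, tensored with $V_m$. This proves \eqref{mero}. The same argument without growth conditions shows that \eqref{mero} is the sum of the isotypic parts of $H^*(Y^\circ,\OO)$.

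The sheaves $\OO_D(mD)=L^{-m}\boxtimes\OO(m)$, $m\geq1$, have no sections, so $H^1(Y,\OO)$ injects into \eqref{mero}. By Lemma \ref{eichler}, a class whose top component has index $m\geq 1$ has nonzero polar part in $H^1(\OO_D(mD))$. Therefore $H^1(Y,\OO)=H^1(\Gamma,\C)$, and (a) follows from the case $m=0$.

The right action trivializes $T_Y(*D)$, and the divergence $T_Y(*D)\to\OO(*D)$ is surjective with kernel $\G_Y(*D)=\bigcup\G_Y^{\leq k}$. On algebraic vector fields on $G$, the divergence has cokernel $H^3(G,\C)=\C$ and kernel
$$\mathfrak{s}=\bigoplus_{k\geq0}\mathfrak{s}_k,\qquad \mathfrak{s}_k=(S_{k+2}\otimes V_k)\oplus(S_k\otimes V_{k+2}).$$
This two-term complex splits equivariantly. So \eqref{mero} gives
$$H^2(Y,\G_Y(*D))=H^2(\Gamma,\mathfrak{s})\oplus H^1(\Gamma,\C)\subset H^2(Y^\circ,\G).$$
The first summand is $H^2(\Gamma,\C)\otimes V_2$, since $H^2(\Gamma,S_m)=0$ for $m\geq1$. It dies in $H^4(Y^\circ,\C)=H^1(\Gamma,H^3(G,\C))$, and the second summand maps isomorphically onto this group.

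Comparing representations in \eqref{graded}, we see that the fields in $\mathfrak{s}_k$ lie in $\G^{\leq k}$, and that their leading terms are all the sections of $\G_k$ on $\PP^1\times\PP^1$. By Lemma \ref{eichler}, $H^1(Y,\G_Y^{\leq k})\to H^1(D,\G_k)$ is then surjective for all $k\geq0$. Hence $H^2(\G_Y^{\leq k-1})\to H^2(\G_Y^{\leq k})$ is injective for all $k\geq0$, and (b) follows.
\end{proof}

Given $\mu=(\mu^1,\mu^2)\in H^1(C,L^{-3})\otimes V_1$, let $\eta(\mu)\in H^1(\Gamma,S_3)\otimes V_1$ be the class given by Lemma \ref{eichler}. We also view it in $H^1(Y,\G_Y^{\leq1})$. For a bridge with $U=U_1\sqcup U_2$, and $L^{-3}$-valued $(0,1)$-forms $\mu,\mu'$ on the two boundary curves, put
$$B(\mu,\mu')=\int_{\Gamma\backslash U_2}\mu'(w)\int_{U_1}\frac{\mu(z)}{(z-w)^5}\,d^2z\,d^2w .$$

\begin{lemma}\label{spinhalf}
(a) Let $Y,Y'$ be caps with a common boundary component $(C,L)$, on which the classes $\mu$ agree. The neighborhoods of $C\times\PP^1$ in $Y$ and $Y'$ are isomorphic up to terms of weight $\leq-4$. The two classes $\eta(\mu)$ in $H^1(\G^{\leq1}/\G^{\leq-3})$ differ by the image of
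$$\pm\tfrac14(P_Y-P_{Y'})\,\mu\in H^1(C,L)\otimes V_1=H^1(\G_{-1}).$$

(b) For a bridge with boundary classes $\mu,\mu'$, the bracket $[\eta,\eta]\in H^2(\Gamma,\mathfrak{s})\cong V_2$ is a fixed nonzero multiple of the symmetric part of the $2\times2$ matrix $M=(B(\mu^a,\mu'^b))$.
\end{lemma}
\begin{proof}
The highest weight vectors for the right action in $S_3\otimes V_1\subset\mathfrak{s}_1$ are
$$\theta_f=fw_1\de_z-\tfrac13f'w_1(w_1\de_{w_1}+w_2\de_{w_2})-\tfrac16f''\de_{w_2},$$
where $f(z)$ is a cubic polynomial. Modulo weight $\leq-3$ this formula makes sense for every holomorphic $f$. It extends by right equivariance to a sheaf map from $L^{-3}\otimes V_1$ to the direct image of $\G^{\leq1}/\G^{\leq-3}$, which sends $\mu$ to the class of $\eta(\mu)$.

Let $\ti z=\phi(z)$ relate projective coordinates of $P_Y$ and $P_{Y'}$, and put $\psi=(\phi')^{-1/2}$. Consider the map
$$(z,w_1,w_2)\mapsto(\phi,\ \psi w_1,\ \psi w_2+\psi'/w_1).$$
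It preserves volume, is compatible with composition, and is the left action when $\phi$ is a M\"obius map. By \eqref{trans} it agrees with its analog in the chart $w_2\neq0$ up to weight $\leq-4$. So these maps glue to the required isomorphism, which is right equivariant. A direct computation shows that $\theta_f$ is carried to $\theta_{\ti f}+\frac12\psi''f\,\de_{\ti w_2}$, where $\ti f=\psi^{-3}f$. Since $\psi''/\psi$ is $-\frac12$ times the Schwarzian derivative of $\phi$, we obtain (a).

For (b), we compute
$$[\theta_1,\theta_{z^3}]-3[\theta_z,\theta_{z^2}]=-\tfrac23w_1\de_{w_2}.$$
So the component of the bracket in $S_0\otimes V_2$ is a nonzero multiple of the invariant skew form on $S_3$, tensored with the product $V_1\otimes V_1\to V_2$. It remains to compute cup products in $H^1(\Gamma,S_3)$. Let $\Theta$ be a section of $\OO(3)$ on $\PP^1$ such that $\db\Theta$ is $\mu^a$ on $U_1$ and zero elsewhere. The cocycle $\gamma^*\Theta-\Theta$ represents $\pm\eta(\mu^a,0)$. On $\Gamma\backslash U_2$ it comes from the section $\de_z^4\Theta$ of $L^5$, which is a multiple of the inner integral in $B$. Its cup product with any class is therefore the Serre pairing of $\de_z^4\Theta$ with the image of that class in $H^1(\Gamma\backslash U_2,L^{-3})$. So classes from the same end pair to zero, and classes from opposite ends pair by a multiple of $B$.
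\end{proof}

We will also need a large supply of caps. The proof below uses the twisting construction of Kerckhoff-Thurston \cite{KT}. See Ito \cite{It} for a similar statement without spin structures.

\begin{lemma}\label{span}
Let $(C,L)$ be a connected spin curve of genus at least $2$ with $h^0(L)$ even. The projective structures $P_Y$ of the Schottky caps with boundary $(C,L)$ do not lie in an affine hyperplane.
\end{lemma}
\begin{proof}
The Bers slice is a bounded open subset of the affine space of projective structures on $C$, and maximal cusps are dense in its boundary \cite{Mc}. So it suffices to approximate the maximal cusp of each pants decomposition $\mathcal{P}$.

Since $L$ is even, it extends over some handlebody $H$ \cite{Jo}. We apply to $H$ a high power of a suitable pseudo-Anosov map, chosen to preserve $L$. In this way we arrange that every meridian has distance at least $3$ from $\mathcal{P}$ in the curve complex \cite{He}. Push $\mathcal{P}$ into $H$ and remove it. The result is irreducible and atoroidal, and $C$ is incompressible in it. By Thurston's theorem it has a geometrically finite structure with conformal boundary $C$. In its boundary subgroup the curves of $\mathcal{P}$ are parabolic, so this subgroup is the maximal cusp.

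By the Dehn filling theorem for geometrically finite manifolds \cite{BO,Co}, the $1/2n$ fillings have convex cocompact structures with conformal boundary $C$ for $n$ large, whose holonomies converge to that of the unfilled manifold. These fillings are handlebodies, obtained from $H$ by even powers of Dehn twists, so $L$ extends over them. Their projective structures converge to the cusp, because the holonomy map is proper and injective on the projective structures of $C$ \cite{GKM}.
\end{proof}

\section{A smoothing criterion}\label{sectsm}

Let $X$ be a disjoint union of Calabi-Yau threefolds, with fixed holomorphic volume forms. We call a line bundle $L$ on a component \emph{good} if it is a sufficiently high power of an ample bundle and $h^0(L)$ is even. A general point $p$ of the Grassmannian $Gr=Gr(2,H^0(L))$ cuts out a smooth connected curve $C_p$ of genus $L^3+1$, with normal bundle $\nu=L\oplus L$ and canonical bundle $L^2$. We have $H^1(X,\OO)=H^0(X,TX)=0$. So the Koszul complex and Serre vanishing give
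$$H^0(C_p,\nu)=T_pGr,\qquad h^0(C_p,L)=h^0(L)-2,\qquad H^0(C_p,TX)=0.$$
In particular $L|_{C_p}$ is an even spin structure. Let $\mu\in H^1(C_p,L^{-3})\otimes\C^2$ be the class of the extension $0\to T_{C_p}\to TX\to\nu\to0$. The induced map $\kappa:H^0(\nu)\to H^1(T_{C_p})$ is injective.

A \emph{configuration} consists of:
\begin{itemize}
\item disjoint smooth curves $C_i=C_{p_i}$, with union $C$;
\item caps $Y_\alpha$, whose boundary components are identified with the spin curves $C_i$, each curve being used once;
\item volume preserving isomorphisms of the $\nu_i$ with the bundles $L\otimes\C^2$ of the caps;
\item weights $t_\alpha=c_\alpha^2\in\C^*$.
\end{itemize}
We write $t_i$ for the weight of the cap attached to $C_i$. The curves are grouped in \emph{clusters}. Those of one cluster come from a small ball in an affine chart of one Grassmannian, and curves from the balls of different clusters are disjoint. Configurations are parametrized by a manifold $\mathcal{B}$. Its coordinates are the $p_i$, the $c_\alpha$, and one element of $G$ for each bridge, which changes the isomorphism at the second end.

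The exceptional divisor $D$ of the blowup $\ti X$ of $X$ along $C$ has normal bundle $\NN$. We glue it to $Y=\bigsqcup Y_\alpha$ and obtain a normal crossing space $Z=\ti X\cup_DY$.

\subsection*{Deformations}
Over a local Artin algebra, with given elements $\tau_\alpha$ in its maximal ideal, we consider deformations of $Z$ glued from trivial charts away from $D$ and from \emph{neck} charts in $\{xy=\tau_\alpha\}\subset\NN\oplus\NN^{-1}$. On neck charts, the gluing maps must multiply $x$, $y$ and $\omega$ by $e$, $e^{-1}$ and $e^{-2}$, for some unit $e$. Away from $D$ they must preserve the volume form, which is $x^2\omega$ on the side of $X$ and $y^{-2}\omega$ on the side of $Y$.

The infinitesimal automorphisms form the kernel $\G_Z$ of a surjective divergence operator on the logarithmic tangent sheaf. By the usual \v Cech argument, this deformation functor has the finite-dimensional tangent and obstruction spaces $H^1(\G_Z)$ and $H^2(\G_Z)$. Let $\G_X^{\geq k}$ be the sheaf of divergence-free sections of $T_{\ti X}(-\log D)(-kD)$. Then
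\begin{equation}\label{ses}
0\to\G_Y^{\leq-1}\to\G_Z\to\G_X^{\geq0}\to0 .
\end{equation}

Contraction with the volume form identifies $\G_X^{\geq-2}$ with the closed logarithmic $2$-forms. By Deligne's degeneration theorem \cite{De},
\begin{equation}\label{deligne}
H^q(\G_X^{\geq-2})=F^2H^{q+2}(X\setminus C,\C).
\end{equation}
These groups form holomorphic vector bundles over $\mathcal{B}$, compatibly with base change.

Let $\mathcal{Q}_i$ be the sheaf $\G_X^{\geq-2}/\G_X^{\geq0}$ on the $i$-th component $D_i$ of $D$. Its graded pieces are $\G_{-1}$ and $\G_{-2}$. By \eqref{graded}, $H^1(\G_{-1})=H^1(\nu_i)=T^*_{p_i}Gr$ and $H^2(\G_{-1})=0$. By Deligne's theorem for $\NN\setminus D_i\simeq C_i\times S^3$, we have $H^0(\G_{-2})=0$ and $H^1(\G_{-2})=\C$. Therefore
$$0\to T_{p_i}^*Gr\to H^1(\mathcal{Q}_i)\to\C\to0,$$
where the last map is the period over a $3$-sphere linking $C_i$. Define
$$E=\mathrm{coker}\Big(F^2H^3(X\setminus C)\to\bigoplus_iH^1(\mathcal{Q}_i)\Big)=\ker\big(H^2(\G_X^{\geq0})\to H^4(X\setminus C,\C)\big).$$

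\subsection*{The deformation modulo $\tau^2$}
Put $\tau_\alpha=c_\alpha\tau$. All choices below are made holomorphically in the parameters. Near $D$, identify $\ti X$ and $Y$ locally with $\NN$ and $\NN^{-1}$, by volume preserving maps that are the identity to leading order. On $Y$ we choose them to commute with $-1\in G$. The transition maps are then
$$g^X=1+a+(\text{weights}\geq2),\qquad g^Y=1+b+(\text{weights}\leq-4),$$
where $a$ and $b$ are cocycles with values in $\G_1$ and $\G_{-2}$. Both maps extend to the neck charts. By Lemma \ref{spinhalf}(a) we can take $b$ to be independent of the cap.

The cocycle $a$ represents the extension class of $T\ti X|_D$. Its component in the second summand of \eqref{graded} vanishes, because the pencil $p_i$ extends the projection $D_i\to\PP^1$ to a neighborhood of $D_i$. Its first component is $\mu$. So we can represent $\eta(\mu)$ by a cocycle $\eta$ which is odd under $-1$ and has leading term $a$. On overlaps of neck charts write $\eta=a+\eta'$, where $\eta'=\eta_{-1}+\cdots$ has weight $\leq-1$. On the other overlaps in $Y$ put $\eta'=\eta$.

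We now glue by $g^Xg^Y\exp(\tau_\alpha\eta')$, using only the factors that are defined on a given overlap. Modulo $y^2$ this is the trivial deformation of $\ti X$. Modulo $x^2$ it is the first order deformation $\tau_\alpha\eta$ of $Y$. So the cocycle condition holds modulo $x^2y^2=\tau_\alpha^2$, and we have constructed a deformation modulo $\tau^2$ over $\mathcal{B}$.

On $\ti X\setminus D$ the gluing differs from the trivial one by $\tau_\alpha^2(b+\eta_{-1})+O(\tau^3)$. Since the failure of the cocycle condition is divisible by $\tau^2$ on the neck charts, the \v Cech differential of $b+\eta_{-1}$ lies in $\G_X^{\geq0}$. Thus $b+\eta_{-1}$ defines classes $\pi_i\in H^1(\mathcal{Q}_i)$. By \eqref{trans} they all have the same nonzero period. We define the \emph{force}, and the \emph{torque} on each bridge, by
$$F=[(t_i\pi_i)_i]\in E,\qquad T_\alpha=\mathrm{Sym}\big(B(\mu^a,\mu'^b)\big)\in V_2 .$$

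Let $R(p,q)$ be the resultant on $X$ of the four sections given by $p$ and $q$, in an affine chart of $Gr$. It vanishes exactly when $C_p$ meets $C_q$.\begin{lemma}\label{force}
There is an exact sequence of vector bundles
$$0\to\bigoplus_iT^*_{p_i}Gr\to E\to\mathrm{span}\{[C_i]\}\to0,$$
in which $F$ maps to $\sum t_i[C_i]$. Suppose that the weights of each cluster add up to zero. Then, up to a nonzero constant factor, the components of $F$ are
\begin{equation}\label{forceeq}
F_i=\sum_{j\sim i,\ j\neq i}t_j\,d_{p_i}\log R(p_i,p_j)+t_i\sigma_i+\sum_{j\not\sim i}t_j\,e(p_i,p_j).
\end{equation}
Here $j\sim i$ means that the curves are in the same cluster, and $e$ is holomorphic on the product of the two balls. The covector $\sigma_i$ depends only on $p_i$ and its cap, and is holomorphic in these. Replacing the cap $Y$ by $Y'$ changes $\sigma_i$ by a fixed nonzero multiple of $\kappa^*(P_Y-P_{Y'})$.
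\end{lemma}
\begin{proof}
By the Gysin sequence, $F^2H^3(X\setminus C)$ is an extension of the space of linear relations among the $[C_i]$ by $F^2H^3(X)$. If a class $\xi$ extends across $C_p$, then its polar part there is the covector $s\mapsto\int_{C_p}\iota_s\xi$, up to a universal constant. As $p$ varies this is a fiber integral over the universal curve. It is therefore a closed holomorphic $1$-form on the part of $Gr$ where $C_p$ avoids the poles of $\xi$. For $\xi\in F^2H^3(X)$ it is defined on all of $Gr$, so it vanishes. This gives the exact sequence.

For each cluster fix an auxiliary curve $C_{p_0}$ of the same family, disjoint from all clusters. For $q$ in the ball of the cluster choose, holomorphically, a class $\xi_q\in F^2H^3(X\setminus(C_q\cup C_{p_0}))$ whose period around $C_q$ is that of the $\pi_i$. A logarithmic representative of $\xi_q$ grows at most like the inverse cube of the distance to the two curves. Hence its $1$-form has at most simple poles along the irreducible hypersurfaces $R(\cdot,q)=0$ and $R(\cdot,p_0)=0$. A small loop around the first of these sweeps out a $3$-cycle that links $C_q$ once. So the $1$-form is a universal nonzero multiple of $d\log(R(\cdot,q)/R(\cdot,p_0))$.

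The class $\sum t_j\xi_{p_j}$ has no period around the auxiliary curves, so it lies in $F^2H^3(X\setminus C)$. Subtracting its polar parts from $(t_i\pi_i)$ gives \eqref{forceeq}. The terms with $R(p_i,p_0)$ add up to a multiple of $t_i$, and are included in $\sigma_i$. The last assertion follows from Lemma \ref{spinhalf}(a). Indeed $H^0(\G_1)=0$, so $H^1(\G_{-1})$ injects into the odd part of $H^1(\G^{\leq1}/\G^{\leq-3})$.
\end{proof}

\begin{proposition}\label{smooth}
Suppose that $(F,(T_\alpha))$ vanishes transversally at a point of $\mathcal{B}$, and that the dual graph of $Z$ is a tree. Then the corresponding space $Z$ is the central fiber of a proper family $\mathcal{W}\to\Delta$ with smooth total space and smooth general fiber, such that $K_{\mathcal{W}}(-2Y)$ is trivial.
\end{proposition}
\begin{proof}
We first bound the number of obstructions. Let $o\in H^2(\G_Z)$ be the obstruction to lifting some deformation along a small extension with kernel $\C\epsilon$. We claim that the images of $o$ in $H^4(X\setminus C,\C)$ and $H^4(Y^\circ,\C)$ vanish. On each of these manifolds the deformation is given by a closed decomposable $3$-form with coefficients in the Artin algebra. If $\Omega'$ is any decomposable lift of it, then $d\Omega'$ is $\epsilon$ times a form in $F^2$ which represents $o$. This form is exact, which proves the claim.

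It follows that $o|_{\ti X}\in E$. If $o|_{\ti X}=0$, then by \eqref{ses} and Lemma \ref{cohom}(b) the class $o$ is determined by its restriction to $Y^\circ$, which lies in $\bigoplus_\alpha H^2(\Gamma_\alpha,\C)\otimes V_2$. So all obstructions lie in a fixed subspace of dimension at most
$$n=\dim E+3\,\#\{\text{bridges}\}.$$
Hence the hull of our functor over $\Lambda=\C[[\tau_\alpha]]$ \cite{Sc} has the form $\Lambda[[s]]/(k_1,\dots,k_n)$. Here $s$ denotes coordinates on $H^1(\G_Z)$, and the $k_j$ lie in the ideal $(\tau_\alpha)+(s)^2$.

Next we consider the obstruction to extending the deformation constructed above modulo $\tau^3$. By construction its restriction to $\ti X$ is $\pm F$. Its restriction to $Y_\alpha^\circ$ is $\frac12t_\alpha[\eta,\eta]$. This vanishes for a Schottky cap, and for a bridge it is a nonzero multiple of $T_\alpha$, by Lemma \ref{spinhalf}(b). So at the given point the extension exists. Conversely, suppose that it exists over an Artinian subspace of $\mathcal{B}$. Then $F$ and the $T_\alpha$ vanish on that subspace, because \eqref{deligne}, the $H^1(\mathcal{Q}_i)$ and the summands $H^2(\Gamma_\alpha,\C)\otimes V_2$ commute with base change.

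Let $(\mathcal{R},\mathfrak{m})$ be the completed local ring of $\mathcal{B}$ at the given point. Lift the classifying map of our deformation over $\mathcal{R}[\tau]/\tau^2$ to a $\Lambda$-homomorphism $\varphi:\Lambda[[s]]\to\mathcal{R}[[\tau]]$. Then $\varphi(k_j)=\tau^2h_j$, and we let $\bar h_j\in\mathcal{R}$ be the value of $h_j$ at $\tau=0$.

Over the closed point, $\varphi(k_j)$ modulo $\tau^3$ does not depend on the lift, and it vanishes for some lift. Hence $\bar h_j\in\mathfrak{m}$. Over $\mathcal{R}/(\mathfrak{m}^2,\bar h_1,\dots,\bar h_n)$ the map $\varphi$ provides an extension modulo $\tau^3$, so $(F,(T_\alpha))$ vanishes there. Thus its $n$ independent differentials lie in the span of the $d\bar h_j$, and these are independent too. The implicit function theorem now solves $h_1=\dots=h_n=0$ along a formal arc parametrized by $\tau$. We obtain a formal deformation of $Z$ with $\tau_\alpha=c_\alpha\tau+O(\tau^2)$.

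The compact space $Z$ has a versal analytic deformation \cite{Gr}. By Artin approximation \cite{Ar} there is a family $\mathcal{W}\to\Delta$ which agrees with the formal one modulo $\tau^2$. Since $c_\alpha\neq0$, its total space and general fiber are smooth, after shrinking $\Delta$.

Finally, $K_{\ti X}=\OO(D)$ and $K_Y=\OO(-3D)$, so $K_{\mathcal{W}}(-2Y)$ is trivial on each component of $Z$. It is trivial on $Z$, because the dual graph is a tree. For the same reason, Mayer-Vietoris and Lemma \ref{cohom}(a) give $H^1(Z,\OO)=0$. So a trivializing section extends to a neighborhood of $Z$.
\end{proof}

\section{Nondegeneracy}\label{secteq}

We start with the torque.

\begin{lemma}\label{torque}
Let $L,L'$ be good line bundles on Calabi-Yau threefolds $X,X'$, with $L^3=L'^3$. There are smooth curves $C_p\subset X$ and $C_{p'}\subset X'$, and a bridge between them, for which $M=(B(\mu^a,\mu'^b))$ is invertible.
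\end{lemma}
\begin{proof}
Choose sections $f_1,f_2$ of $L$ which have the $2$-jets $(\zeta,xy)$ at one point and $(xy,\zeta)$ at another, in local coordinates $(x,y,\zeta)$, and which are otherwise general. By Bertini's theorem they cut out an irreducible curve with exactly two nodes, and the nodes can be smoothed independently. For small $q>0$ we get smooth curves $C_q$ with two collars, each of the form $\{\zeta=0,\ xy=q\}$ in suitable coordinates. We construct $C_q'\subset X'$ in the same way.

Choose orientation reversing diffeomorphisms $C_q\to C'_q$ which are given by $x\mapsto\bar x$ on the collars and are uniformly quasiconformal elsewhere. We can arrange that they match the spin structures. Indeed, the two quadratic forms on $H_1(C_q,\mathbb{Z}/2)$ agree on the cores of the collars, where $(dx/x)^{1/2}$ is single valued. So they differ by intersection with a simple closed curve disjoint from the collars. Their Arf invariants are equal, and therefore the Dehn twist along this curve carries one to the other. This defines the bridge.

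Let $\chi$ be a fixed smooth function of $\log|x|/\log q$ which goes from $0$ to $1$ in the middle third of the collar. On each collar, split $TX\to\nu$ by the vector fields $\de_\zeta$ and $q^{-1}(\chi\,x\de_x+(1-\chi)y\de_y)$. Extend this splitting to the rest of the curve, uniformly smoothly in $q$. Applying $\db$ we obtain a representative $\mu=\mu_1+\mu_2+\mu_0$. Here $\mu_0$ is uniformly bounded in the hyperbolic norm, and on the $k$-th collar
$$\mu_k=q^{-1}\,\db\chi\,(x\de_x)^{3/2}\otimes(e_k+o(1)).$$
The vectors $e_1,e_2\in\C^2$ correspond to the members of the pencil that are singular at the two nodes, so they are independent. The same holds for $\mu'$.

Put $\infty$ in the limit set $\Sigma$. By Koebe's theorem, any $L^{-3}$-valued $(0,1)$-form $\beta$ on $C_q$ satisfies
\begin{equation}\label{koebe}
|\beta(z)|\leq K\|\beta\|_\infty\,\mathrm{dist}(z,\Sigma)^{1/2}\leq K\|\beta\|_\infty|z-w|^{1/2}
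\end{equation}
for $z\in U_1$ and $w\in U_2$. The norms are hyperbolic and $K$ is universal. It follows that $|B(\beta,\beta')|\leq K'\|\beta\|_\infty\|\beta'\|_{L^1}$. So the terms that involve $\mu_0$ or $\mu_0'$ contribute $O(q^{-1})$ to $M$.

Let $\ell=2\pi^2/|\log q|$, which is the asymptotic length of the cores. Our group is obtained from the Fuchsian group of $C_q$ by a uniformly quasiconformal map, which is conformal over the collars. Take $w\in U_2$ over the middle third of the $l$-th collar. Conjugate so that the corresponding axis has endpoints $0,\infty$ and the preimage of $w$ has modulus one, and let the quasiconformal map fix $0,1,\infty$. As $q\to0$ the lifts of this collar exhaust the two half planes, so the quasiconformal maps converge to the identity. Moreover $x\de_x\sim\pm(\ell/2\pi i)\,z\de_z$.

Hence, up to the choice of signs, $q\ell^{-3/2}\mu_k$ converges almost everywhere to $0$ if $k\neq l$. If $k=l$ it converges to a nonzero multiple of $\db\chi\,z^{3/2}\otimes e_k$, where $\chi$ is now a function of $\arg z$. By \eqref{koebe} and dominated convergence, the normalized inner integral in $B$ converges, uniformly in $w$, to $\delta_{kl}e_k$ times a nonzero multiple of
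$$\int_0^{i\infty}\frac{z^{3/2}\,dz}{(z-w)^5}=c\,w^{-5/2},\qquad |c|=\frac{\Gamma(5/2)^2}{\Gamma(5)}\neq0 .$$
The outer integral then reduces to $\int dw/w\sim\ell$ along the core. Along a subsequence we get
$$q^2\ell^{-4}M\longrightarrow c_1\,e_1\otimes e_1'+c_2\,e_2\otimes e_2',\qquad c_1c_2\neq0,$$
and this matrix is invertible.
\end{proof}

The interaction of nearby curves is governed by the resultant of two sections on a curve.

\begin{lemma}\label{hess}
Let $L$ be a very ample line bundle of degree $d$ on a smooth curve $C$ of positive genus, and let $H=H^0(C,L)$. Let $R_0$ be the resultant on $H\oplus H$. Then the Hessian of $\log R_0$ is nondegenerate at a general point.
\end{lemma}
\begin{proof}
Otherwise the Hessian determinant of the homogeneous polynomial $R_0$ vanishes identically. By the identity of Gordan and Noether \cite{GN}, for general $v\in H\oplus H$ there is then $u\neq0$, depending polynomially on $v$, such that
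$$\mathrm{Hess}\,R_0(v)\,u=0,\qquad R_0(v+\lambda u)=R_0(v)\quad\text{for all }\lambda\in\C.$$
So the sections $v+\lambda u$ of $L\oplus L$ have no zeros. Consequently $u$ vanishes at every zero of $\det(v,u)\in H^0(L^2)$, and this section is not identically zero. Let $b>0$ be the divisor of common zeros of the components of $u$. Let $w$ be the nowhere vanishing section of $L(-b)^{\oplus2}$ induced by $u$.

Suppose first that $\deg b=d$. Then $u=\beta w$, with $\beta\in H$ and $w\in\C^2$, and $\beta$ vanishes at all zeros of $\det(v,w)$. Every member of a general pencil has at least $d-1$ distinct zeros. So $\beta/\det(v,w)$ has degree at most one, and is constant. Thus $u=Av$ for a $2\times2$ matrix $A$. But $R_0(Av)=(\det A)^dR_0(v)$, so the Hessian is nondegenerate on such vectors. This is a contradiction.

Now suppose that $\deg b<d$, and put $h=\dim H$, $k=h^0(b)$ and $l=h^0(L(-b))$. We count parameters on an open set of $v$ where these numbers and all multiplicities are constant. The divisor of $\det(v,u)$ has the same support as $b$, and it stays in $|L^2|$. Differentiating Abel's theorem and using Riemann-Roch, we see that $b$ moves in a family of dimension at most $h^0(b_{\rm red})-1\leq k-1$. Given $b$, the section $w$ has $2l-1$ parameters up to scale. Given $b$ and $w$, the section $\det(v,w)$ is known up to scale, and it determines $v$ up to $H^0(\OO(b))\,w$. Therefore
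$$2h\leq(k-1)+(2l-1)+(k+1),$$
that is, $k+l\geq h+1$. It follows that the finite map $|b|\times|L(-b)|\to|L|$ is surjective.

The monodromy group of a general hyperplane section is the full symmetric group \cite[Chapter III]{ACGH}. So any $\deg b$ points of such a section form a divisor equivalent to $b$. Then two distinct points of $C$ are linearly equivalent, which is absurd.
\end{proof}

Lastly we turn to vortices. An \emph{equilibrium} consists of distinct points $\lambda_1,\dots,\lambda_n\in\C$ and weights $t_i\in\C^*$ such that
\begin{equation}\label{vortex}
\sum_it_i=0,\qquad \sum_{j\neq i}\frac{t_j}{\lambda_i-\lambda_j}=0\quad\text{for all }i.
\end{equation}
Multiplying by $t_i\lambda_i$ or $t_i\lambda_i^2$ and summing, we obtain
\begin{equation}\label{ident}
\sum_{i<j}t_it_j=\sum_{i<j}t_it_j(\lambda_i+\lambda_j)=0,\qquad \sum_it_i^2=\sum_it_i^2\lambda_i=0 .
\end{equation}
The kernel of the quadratic form
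\begin{equation}\label{quad}
\sum_{i<j}\frac{t_it_j}{(\lambda_i-\lambda_j)^2}(y_i-y_j)^2
\end{equation}
contains $(1,\dots,1)$ and $(\lambda_1,\dots,\lambda_n)$. If it is spanned by these two vectors, we say that the equilibrium is \emph{nondegenerate}.

\begin{lemma}\label{vort}
Let $\sigma^0,\dots,\sigma^m\in\C^m$ be affinely independent, and let $\sigma^*\in\C^m$. There are a manifold $\mathcal{E}$ of nondegenerate equilibria, and labels $\sigma_i\in\{\sigma^0,\dots,\sigma^m,\sigma^*\}$ with the label $\sigma^*$ used exactly once, such that
$$\Big(\sum t_i^2\sigma_i,\ \sum t_i^2\lambda_i\sigma_i\Big):\mathcal{E}\to\C^{2m}$$
has a transverse zero.
\end{lemma}
\begin{proof}
Take a nondegenerate equilibrium, and some simple zeros $\zeta_j$ of $\phi(z)=\sum t_i/(z-\lambda_i)$. We can add vortices with arbitrary small weights $s_j$ near the $\zeta_j$, as follows. Adjust the old weights holomorphically in $s$, so that the sum of all weights and the sum of their squares stay zero. Keep $\lambda_1,\lambda_2$ fixed. The equations \eqref{vortex} for $i=1,2$ then follow from the others. At $s=0$ the others have invertible Jacobian in the remaining positions. So the implicit function theorem applies, and for $s_j\neq0$ the new equilibrium is nondegenerate.

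Adding one vortex replaces a simple zero of $\phi$ by two simple zeros. We start from $\phi=3z/(z^3-1)$, which defines a nondegenerate equilibrium and has a simple zero. By induction we obtain a nondegenerate equilibrium with at least $3m+1$ simple zeros. Give all its vortices the label $\sigma^0$. Now add $3m+1$ vortices at once: three with each label $\sigma^1,\dots,\sigma^m$, and one with label $\sigma^*$. Write their weights as $s_j=\delta a_j$. By \eqref{ident}, the map in the statement, divided by $\delta^2$, is
$$\Big(\sum_ja_j^2(\sigma_j-\sigma^0),\ \sum_ja_j^2\zeta_j(\sigma_j-\sigma^0)\Big)+O(\delta).$$
For $\delta=0$ and $a_*=0$, its vanishing means that $\sum a_j^2=\sum a_j^2\zeta_j=0$ for each triple. These equations have a transverse solution with all $a_j\neq0$. It persists for small nonzero $\delta$ and $a_*$.
\end{proof}

\section{Proof of the main theorem}\label{sectpf}

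\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{smooth} to $X=X_0\sqcup\dots\sqcup X_r$.

For $k\geq1$ choose an ample bundle $A_k$ on $X_k$ with $d_k=A_k^3\geq3$. On $X_0$ we have $\OO(a,b)^3=12ab^2+2b^3$. So $\OO(d_k-2,12)$ and $A_k^{\otimes12}$ have the same self-intersection. Passing to a common high and divisible power we get good line bundles. Lemma \ref{torque} gives a \emph{base curve} in $X_k$, one in $X_0$, and a bridge between them with $M$ invertible. This condition is open, so we may assume that the $r$ base curves in $X_0$ are disjoint.

Changing the isomorphism at the second end of a bridge replaces $M$ by $Mg$, with $g\in G$. The equation $\mathrm{Sym}(Mg)=0$ has a solution, at which its derivative in $g$ is invertible. So the equations $T_\alpha=0$ are transverse, and they determine each $g$ as a holomorphic function of the two curves of its bridge. From now on we impose them.

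We will place a cluster near each of the $2r$ base curves. Consider one of them, $C=\{f=0\}$ with $f=(f_1,f_2)$. Identify $H=H^0(C,L)$ with a complement of the pencil, and use $u\mapsto f+u$, for $u\in H\oplus H$, as a chart of $Gr$. The resultant is invariant under $SL(4,\C)$, so up to a constant
$$\log R(u,u')=\Phi\Big(\frac{u+u'}2,\,u-u'\Big),\qquad \Phi(m,v)=\log\mathrm{Res}_X(f+m,v).$$
Here $\Phi(m,\lambda v)-\Phi(m,v)$ depends only on $\lambda$, and $\Phi(0,\cdot)=\log R_0$. By Lemma \ref{hess} we can fix $v$ such that $R_0(v)\neq0$ and the Hessian of $\log R_0$ at $v$ is nondegenerate.

Since $\kappa$ is injective, Lemmas \ref{span} and \ref{force} provide Schottky caps for $C$ whose covectors $\sigma^0,\dots,\sigma^m$ form an affine basis of $(H\oplus H)^*$. Let $\sigma^*$ be the covector of the bridge. Take $\mathcal{E}$ and the labels from Lemma \ref{vort}. For $(\lambda,t)\in\mathcal{E}$, $y_i\in H\oplus H$ and small $\epsilon\neq0$, consider the curves
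$$u_i=\epsilon w_i,\qquad w_i=\lambda_iv+\epsilon y_i .$$
They are smooth and disjoint. Give the $i$-th curve the weight $t_i$ and a cap of the topological type prescribed by its label. We do this for all the base curves, with the same $\epsilon$. Then we rescale the weights of each cluster in $X_0$ so that the two ends of every bridge have the same weight. This rescaling does not affect the conclusion of Lemma \ref{vort}.

The weights of each cluster add up to zero, so the last sum in \eqref{forceeq} is $O(\epsilon)$. Therefore
$$t_iF_i=\epsilon^{-1}\de_{w_i}\Psi_0+\de_{w_i}\Psi_1+t_i^2\sigma_i+O(\epsilon),$$
where $\sigma_i$ is now evaluated at the base curves, and
$$\Psi_0=\sum_{i<j}t_it_j\log R_0(w_i-w_j),\qquad \Psi_1=\sum_{i<j}t_it_j\,\de_m\Phi(0,w_i-w_j)\,\frac{w_i+w_j}2 .$$
By \eqref{vortex} and homogeneity, $w_i=\lambda_iv$ is a critical point of $\Psi_0$. Let $\mathcal{H}$ be the Hessian there. Then $t_iF_i$ extends holomorphically to $\epsilon=0$, with value
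\begin{equation}\label{limit}
(\mathcal{H}y)_i+\de_{w_i}\Psi_1(\lambda v)+t_i^2\sigma_i .
\end{equation}

The form $\mathcal{H}$ is the tensor product of \eqref{quad} with the Hessian of $\log R_0$ at $v$. So its kernel consists exactly of the vectors $(a+\lambda_ib)_i$ with $a,b\in H\oplus H$, and its image is their annihilator. The function $\de_m\Phi(0,\cdot)$ is homogeneous of degree zero. Hence by \eqref{ident}, $\Psi_1$ vanishes identically on the configurations $w_i=a+\lambda_i(v+b)$. Pairing \eqref{limit} with the kernel of $\mathcal{H}$ thus leaves
$$\sum_it_i^2\sigma_i(a)+\sum_it_i^2\lambda_i\sigma_i(b).$$
By Lemma \ref{vort} this linear form in $(a,b)$ has a transverse zero on $\mathcal{E}$. It follows that \eqref{limit} has a transverse zero in the variables $(\lambda,t,y)$, for all clusters at once. This zero persists for small $\epsilon\neq0$.

We have found a point of $\mathcal{B}$ where $F$ and the $T_\alpha$ vanish. Along $\{T_\alpha=0\}$, the image of $dF$ at this point contains $\bigoplus T^*_{p_i}Gr$. By varying the weights of the Schottky caps we see that it also surjects onto $\mathrm{span}\{[C_i]\}$. So the zero is transverse. The dual graph of $Z$ is a tree, and Proposition \ref{smooth} gives a family that satisfies (1). A trivialization of $K_{\mathcal{W}}(-2Y)$ gives the volume forms in (2).

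It remains to prove (3). Topologically, $W_\tau$ is obtained from $X$ by removing tubular neighborhoods of the curves and gluing in the manifolds $N_\alpha\times S^3$. The fundamental group of each boundary component of $N_\alpha$ surjects onto $\pi_1(N_\alpha)$. So by van Kampen's theorem $W_\tau$ is simply connected if all the $X_k$ are.

Finally take a Schottky cap, with handlebody $N$ and boundary $C$. Since $b_1(X)=0$, the Mayer-Vietoris map for the hypersurface $C\times S^3\subset W_\tau$ embeds the nonzero space $H^1(C,\C)/H^1(N,\C)$ into $H^2(W_\tau,\C)$. Its image has zero cup product with all of $H^2(W_\tau,\C)$, because $H^1\cup H^2=0$ on $C\times S^3$. Hence the hard Lefschetz property fails for every class of degree $2$.
\end{proof}

\end{document}
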